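\documentclass[oneside, reqno, 11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper, margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fo}{\mathsf{F}}
\newcommand{\M}{\mathsf{M}}

\title{Optimal rational polynomial and Toom--Cook multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fast multiplication algorithms rely on roots of unity, and the rational numbers contain only two. Adjoining more has cost an unbounded factor since the work of Sch\"onhage and Strassen. We show that this loss can be avoided. Two polynomials of degree less than $n$ can be multiplied with $O(n\sqrt{\log n})$ arithmetic operations using only rational constants. This matches the recent lower bound and determines the complexity of polynomial multiplication, up to a constant factor, over every field of characteristic zero.

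As a consequence, the best evaluation and interpolation phases of Toom--Cook-$k$ cost $\Theta(k\sqrt{\log k})$ operations, whether the points are rational, Gaussian, or arbitrary complex numbers. The proof builds on the recent optimal circuits for the Walsh--Hadamard and complex Fourier transforms. It adds two tools: an in-place simulation of linear circuits with constant overhead, and a reduction from one variable to many whose loss in size does not depend on the number of variables.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Polynomial multiplication underlies long integer multiplication and much of computer algebra. For polynomials with $n$ coefficients, the subquadratic algorithms fall into three groups:
\begin{enumerate}[label=(\roman*)]
\item Toom--Cook-$k$, with $O_k(n^{\log_k(2k-1)})$ operations \cite{Too63,Coo66};
\item Fourier methods that adjoin the roots of unity they need, with $O(n\log n\log\log n)$ operations over any ring \cite{SS71,CK91}; and
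\item Fourier methods over $\C$, where the roots of unity are available.
\end{enumerate}
The third group changed in 2026. OpenAI \cite{Ope26a} first computed the Fourier transform with $o(n\log n)$ operations, and then \cite{Ope26b} proved an upper bound of $n(\log n)^{1/2+o(1)}$ and a lower bound of order $n\sqrt{\log n}$. Alman \cite{Alm26} matched the lower bound for Fourier transforms over $\C$ and for the Walsh--Hadamard transform over $\Q$. Ye \cite{Ye26} did the same in optimal depth.

These results settle polynomial multiplication over $\C$, but they do not pass directly to $\Q$. The constants of the complex circuits lie in number fields of large degree. Moreover, the Sch\"onhage--Strassen recursion doubles the data whenever it halves $\log n$. Even with transforms of cost $\sqrt{\log n}$ per coefficient, it gives $\mu(n)\le 2\mu(\sqrt n)+O(\sqrt{\log n})$ for the cost $\mu$ per coefficient, and hence only $O(\log n)$. Our main theorem removes both obstacles.

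\begin{theorem}\label{thm:main}
Over every field of characteristic zero, the arithmetic complexity of multiplying two polynomials with $n$ coefficients is $\Theta(n\sqrt{\log n})$. The upper bound is attained with rational constants and exactly $2n-1$ non-scalar multiplications.
\end{theorem}

The new part is the upper bound. The lower bound is a short consequence of \cite{Ope26b}. In positive characteristic, the same method determines the exponent of the logarithm.

\begin{theorem}\label{thm:charp}
Over every field, and for every $\epsilon>0$, this complexity is $\Omega(n\sqrt{\log n})$ and $O(n(\log n)^{1/2+\epsilon})$, with constants depending on the field and on $\epsilon$.
\end{theorem}

Table~\ref{tab:bounds} compares these results with the best earlier arithmetic bounds known to us. For polynomials over $\F_2$, Boolean circuits of size $O(n(\log n)^{1/2+\epsilon})$ were given by Tomar \cite[Thm.~5.34]{Tom26}.

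\begin{table}[ht]
\centering
\begin{tabular}{c||c|c|c}
\textbf{Field} & \textbf{Earlier} & \textbf{[Here]} & \textbf{Lower bound}\\ \hline\hline
$\C$ & $n\sqrt{\log n}$ \cite{Alm26} & $n\sqrt{\log n}$ & $n\sqrt{\log n}$\\ \hline
$\Q$, $\Q(i)$, number fields & $n\log n\log\log n$ \cite{SS71,CK91} & $\boldsymbol{n\sqrt{\log n}}$ & $n\sqrt{\log n}$\\ \hline
Positive characteristic & $n\log n\,2^{O(\log^* n)}$ \cite{HHL17} & $n(\log n)^{1/2+\epsilon}$ & $n\sqrt{\log n}$
\end{tabular}
\medskip
\caption{Arithmetic complexity of polynomial multiplication, up to constant factors.}\label{tab:bounds}
\end{table}

\subsection{Toom--Cook and ring extensions}

A Toom--Cook-$k$ algorithm evaluates two polynomials with $k$ coefficients at $2k-1$ points, multiplies the values, and interpolates. Let $q_U$, $q_V$, and $q_{W^T}$ count the additions, subtractions, and multiplications or divisions by constants in the two evaluations and in the interpolation. The leading coefficient in the usual cost bound for the resulting long integer multiplication is
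\begin{equation}\label{eq:leading}
\frac{q_U+q_V+2q_{W^T}+O(k)}{k-1},
\end{equation}
see \cite[\S3.2.3]{SS26}. Bodrato and Zanoni \cite{BZ07} minimised these counts by a search for small $k$. Spiizer and Steiner \cite{SS26} improved on the rational schemes by using Gaussian points, and raised the question of what other ring extensions can gain \cite[\S9]{SS26}.

We determine the order of the optimum as $k$ grows. Let $\mathsf T_\F(k)$ be the least value of $q_U+q_V+2q_{W^T}$ over all choices of points and all operation sequences over the field $\F$.

\begin{theorem}\label{thm:toom}
There are absolute constants $c,C>0$ such that, for all $k\ge2$,
\[
c\,k\sqrt{\log k}\le \mathsf T_\C(k)\le \mathsf T_{\Q(i)}(k)\le \mathsf T_\Q(k)\le C\,k\sqrt{\log k}.
\]
The upper bound is attained at the points $1,2,4,\dots,2^{2k-2}$, by sequences in which all intermediate values are integers and all divisions are exact.
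\end{theorem}

Thus the least possible value of \eqref{eq:leading} is $\Theta(\sqrt{\log k})$. No ring extension improves it by more than an absolute constant factor, even if an operation in the extension is charged as a single rational operation.

\subsection{Our contributions}

The proof of Theorem~\ref{thm:main} has three parts.

\begin{itemize}
\item \textbf{In-place simulation with constant overhead.} A Kronecker product can be computed layer by layer, as in \cite[Lemma~15.1]{Ye26}, but the workspace is then multiplied across the factors. We show that a linear circuit can instead run in place on a batch of inputs, with constant loss (Theorem~\ref{thm:pipeline}). Computing in occupied registers is familiar from Ben-Or--Cleve \cite{BC92} and catalytic computation \cite{BCK14}. Recursive uncomputation, as in \cite{Ben89}, would lose an unbounded factor. We feed the inputs into a pipeline and let them interfere, since the interference is a scalar triangular matrix that is cheap to invert.

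\item \textbf{Fourier transforms with few irrational multiplications.} We use the optimal complex circuits only at orders $O(\log\log n)$, where their constants lie in a small number field. Kronecker products of these circuits then give large transforms, in which nearly all the work consists of rational Walsh--Hadamard transforms (Proposition~\ref{prop:dft}).

\item \textbf{From one variable to many.} Splitting a polynomial into $r$ variables normally enlarges the product by a factor of $2^{r-1}$. We replace this by an absolute constant (Proposition~\ref{prop:reduction}). The plan of using such a reduction with a large fixed $r$ is due to Harvey and van der Hoeven \cite{HH21}, whose reduction is numerical. Ours is algebraic and deforms one group algebra into another. Deformations of algebras are a known source of approximate bilinear algorithms \cite{Bin80,BL16}. Here the deformation is locally trivial, so its parameter can carry data and the usual cost of interpolation disappears.
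\end{itemize}

\subsection{Overview}

In \S\ref{sec:prelim}, we fix the cost model and state the results we quote. The three parts above occupy \S\ref{sec:inplace}, \S\ref{sec:dft}, and \S\ref{sec:reduction}. They are assembled in \S\ref{sec:algorithm}. In \S\ref{sec:toom}, we derive the lower bounds and finish the proofs of the three theorems. In \S\ref{sec:discussion}, we list what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

We write $\log$ for the binary logarithm and $\ln$ for the natural one. In \S\S\ref{sec:prelim}--\ref{sec:complexity}, implied constants in upper bounds are absolute unless a subscript says otherwise. A square matrix is \emph{monomial} if it has exactly one non-zero entry in each row and each column. We put
\[
H=\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad Z=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad \Fo_N=(\zeta_N^{ab})_{0\le a,b<N},
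\]
where $\zeta_N$ is a primitive $N$-th root of unity. The matrix $\Fo_N^2$ is monomial. For coprime $N$ and $N'$, the matrix $\Fo_{NN'}$ equals $\Fo_N\otimes\Fo_{N'}$ up to permutations of rows and columns \cite{Goo58}. We also use the identity behind Bluestein's algorithm \cite{Blu70},
\begin{equation}\label{eq:chirp}
ab=\binom{a+b}2-\binom a2-\binom b2.
\end{equation}

\subsection{Computational model}

\subsubsection{Circuits}
An \emph{arithmetic circuit} over $\F$ starts from inputs and constants, and has gates $\alpha u+\beta v$ with $\alpha,\beta\in\F$, $uv$, and $u/v$. Its cost is the number of gates. Copying and permuting values are free.

A \emph{linear circuit} has only gates of the first kind. A \emph{bilinear circuit} computes linear forms in each of two inputs, multiplies pairs of them, and takes linear combinations of the products. Fixing one input of a bilinear circuit leaves a linear circuit of no greater cost. Let $\M(n)$ be the least cost of a bilinear circuit over $\Q$ for the product of two polynomials with $n$ coefficients, and put
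\[
\mu(x)=\max_{1\le n\le x}\M(n)/n.
\]
By \cite{CK91}, we have $\mu(x)=O(\log^2(2x))$.

A \emph{layered circuit} for a matrix $V$ is a factorisation $V=L_D\cdots L_1$ into rectangular matrices. These are its \emph{layers}, and their non-zero entries are its \emph{wires}.

\subsubsection{Batches}\label{sec:batch}
A circuit for $I_b\otimes A$ applies $A$ to $b$ vectors. By padding with zero vectors, it applies $A$ to any $b'\ge b$ vectors at no more than twice the cost per vector. If $A$ and $A'$ have orders $N$ and $N'$, then $A\otimes A'$ amounts to applying $A$ to $N'$ vectors and then $A'$ to $N$ vectors. Each factor thus supplies a batch for the other.

\subsubsection{Number fields}
Let $K=\Q[\theta]/(g)$ and $L=K[\eta]/(f)$ be number fields, of degrees $\kappa$ and $\delta=\kappa\lambda$ over $\Q$. We store an element of $L$ by its $\delta$ \emph{rational coordinates} in the basis $\theta^i\eta^j$, and always count gates over $\Q$. A rational linear circuit acts on vectors over $L$ at $\delta$ times its cost.

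\begin{lemma}\label{lem:fields}
Two polynomials over $L$ with $e$ coefficients can be multiplied by a bilinear circuit of cost $O(e\delta\,\mu(8e\delta))$. Multiplying an element of $L$ by a constant costs $O(\delta\,\mu(8\delta))$, and only $O(\delta\log^2(2\kappa))$ if the constant lies in $K$.
\end{lemma}

\begin{proof}
Lift the inputs to rational polynomials in three variables. By Kronecker substitution, their product is one univariate product with at most $8e\delta$ coefficients. It remains to reduce modulo $g$ and $f$. A reduction modulo a fixed monic polynomial takes two products with fixed polynomials. Hence the $O(e\lambda)$ reductions modulo $g$ cost $O(\kappa\mu(\kappa))$ each, and the $O(e)$ reductions modulo $f$ cost $O(\delta\mu(4\delta))$ each. This proves the first claim, and the second is the case $e=1$. A constant in $K$ acts separately on the $\lambda$ components over $K$, at a cost of $O(\kappa\mu(8\kappa))$ each.
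\end{proof}

\subsection{Results on Fourier transforms}

We quote two theorems from recent preprints. The first is due to Alman \cite{Alm26} for the number of gates. We use the version with bounded depth, \cite[Thms.~14.1, 14.2]{Ye26}.

\begin{theorem}[Alman, Ye]\label{thm:ye}
There is an absolute constant $c_0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For $k\ge1$, the matrix $H^{\otimes k}$ has a linear circuit over $\Q$ of cost at most $c_02^k\sqrt k$.
\item For $N\ge2$, the matrix $\Fo_N$ has a layered circuit over $\C$ with at most $c_0\sqrt{\log N}$ layers and at most $c_0N\sqrt{\log N}$ wires.
\end{enumerate}
\end{theorem}

Since
\[
H\begin{pmatrix}1&0\\0&3\end{pmatrix}H\begin{pmatrix}1&0\\0&-2\end{pmatrix}H=\begin{pmatrix}8&0\\-10&6\end{pmatrix}
\]
equals $Z$ up to scaling of rows and columns, part (a) shows that $Z^{\otimes k}$ also costs $O(2^k\sqrt k)$ over $\Q$.

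The second theorem comes from \cite{Ope26b}, and we use it in the form given in \cite[\S1.1 and Thm.~E(a)]{Tom26}. Part (b) appears there under a hypothesis on spectral flats, for whose proof see the references in \cite[\S14.3]{Ye26}.

\begin{theorem}[OpenAI]\label{thm:openai}
Let $\F$ be a field.
\begin{enumerate}[label=(\alph*)]
\item For $\epsilon>0$ and $k\ge1$, the matrix $Z^{\otimes k}$ has a linear circuit over $\F$ of cost $O_\epsilon(2^kk^{1/2+\epsilon})$.
\item If $\F$ contains $\zeta_N$, then every linear circuit over $\F$ for $\Fo_N$ has cost $\Omega(N\sqrt{\log N})$.
\end{enumerate}
\end{theorem}

The upper bound in Theorem~\ref{thm:main} uses only Theorem~\ref{thm:ye}.

\section{Computing in place}\label{sec:inplace}

\subsection{Programmes and their Kronecker products}

\begin{definition}
A \emph{round} over a field $K$ is a square matrix that performs updates $x_a\gets x_a+c\,x_b$, with $c\in K^\times$, on pairwise disjoint pairs of coordinates $\{a,b\}$. Its \emph{density} is the fraction of all coordinates that lie in a pair. A \emph{programme} for $A$ with \emph{schedule} $(\rho_1,\dots,\rho_h)$ is a factorisation
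\[
A=\Pi_hE_h\cdots\Pi_1E_1\Pi_0,
\]
where each $\Pi_j$ is monomial and $E_j$ is a round of density at most $\rho_j\le1$. The schedule has \emph{length} $h$ and \emph{weight} $\sum_j\sqrt{\rho_j}$.
\end{definition}

The identity counts as a round. The inverse and the transpose of a round are rounds of the same density.

\begin{lemma}\label{lem:kronecker}
Let $K$ have characteristic zero. Suppose $A_1,\dots,A_m$ have programmes over $K$ with a common schedule of length $h$ and weight $w$. Then $A_1\otimes\dots\otimes A_m$, of order $N$ say, is a product of $h+1$ monomial matrices over $K$ and $h$ rational matrices. The rational matrices have linear circuits of total cost $O(wN\sqrt m)$.
\end{lemma}

\begin{proof}
Conjugation by a diagonal matrix makes every coefficient in a round equal to $1$, and we absorb these diagonal matrices into the $\Pi_j$. Now take the Kronecker product factor by factor. Kronecker products of monomial matrices are monomial.

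Up to permutations, each round is a direct sum of copies of $Z$ and an identity matrix. So the Kronecker product of the $j$-th rounds is a direct sum of matrices $Z^{\otimes k}$. The coordinate $(a_1,\dots,a_m)$ lies in the summand for which $k$ is the number of $i$ such that $a_i$ is in a pair. That summand costs $O(\sqrt k)$ per coordinate. The mean of $k$ over all coordinates is at most $\rho_jm$, so the mean of $\sqrt k$ is at most $\sqrt{\rho_jm}$. Summing over $j$ gives the claim.
\end{proof}

\subsection{From shears to matrices}

For a matrix $V$, let $\mathsf S(V)$ be the map on six blocks of coordinates that adds $V$ times the first block to the second and changes nothing else. The next lemma is a form of Whitehead's lemma. The same device appears as the `three passes' in \cite{Alm26,Ye26}.

\begin{lemma}\label{lem:shears}
If $V^2$ is monomial, then $I_6\otimes V$ is a product of nine copies of $\mathsf S(V)$ and ten monomial matrices, in alternating order.
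\end{lemma}

\begin{proof}
Let $u$ and $v$ be any two blocks. Since $-V^{-1}=V\cdot(-V^{-2})$, each of the updates
\[
v\gets v+Vu,\qquad u\gets u-V^{-1}v,\qquad v\gets v+Vu
\]
is a conjugate of $\mathsf S(V)$ by a monomial matrix. Together they send $(u,v)$ to $(-V^{-1}v,Vu)$. Multiplying the first block by $-V^2$ and exchanging the blocks gives $(Vu,Vv)$. Do this for three disjoint pairs of blocks.
\end{proof}

\subsection{The pipeline}

\begin{theorem}\label{thm:pipeline}
For all integers $B,N^*\ge1$, there is a schedule of weight $O(B)$ and length $O(B\log(2BN^*))$ with the following property. Let $V$ be a matrix of order $N\le N^*$ over a field, such that $V^2$ is monomial. If $V$ has a layered circuit with at most $B$ layers and at most $BN$ wires, then $I_{12B}\otimes V$ has a programme with this schedule over the same field.
\end{theorem}

\begin{proof}
Put $T=2B$. By Lemma~\ref{lem:shears}, it suffices to construct a programme for $\mathsf S(I_T\otimes V)$. This map acts on $12BN$ coordinates. The first two blocks are $u=(u_1,\dots,u_T)$ and $v=(v_1,\dots,v_T)$, where each $u_\tau$ and $v_\tau$ has $N$ coordinates. The other $8BN$ coordinates hold arbitrary values, which we may borrow but must restore.

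\emph{The registers.} Pad the circuit with identity layers, so that it has exactly $B$ layers and at most $2BN$ wires. Repeatedly delete internal nodes that have no incoming wire. Then insert a new node on every wire. This gives
\[
V=M_{2B}\cdots M_1,
\]
where $M_j$ has one non-zero entry in each row for odd $j$, and one in each column for even $j$. There are at most $N+4BN\le 8BN$ nodes. Assign a borrowed coordinate to each, and let $x_j$ be the vector of coordinates at level $j=0,\dots,2B$.

A \emph{tick} consists of two half-ticks. The first performs $x_j\gets x_j+M_jx_{j-1}$ for all odd $j$, and the second does so for all even $j\ge2$.

\emph{The cost of a tick.} The second half-tick is a disjoint union of updates
\[
z\gets z+c_0z_0+\dots+c_{\Delta-1}z_{\Delta-1},\qquad c_k\ne0,
\]
and the numbers $\Delta$ sum to at most $2BN$. For $i=0,1,\dots$ with $2^i<2BN^*$, use one round to perform
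\[
z_k\gets z_k+(c_{k+2^i}/c_k)\,z_{k+2^i}\qquad\text{whenever }2^{i+1}\mid k\text{ and }k+2^i<\Delta.
\]
Afterwards $c_0z_0$ equals the required sum. Add it to $z$ in one round, and then undo the earlier rounds.

Round $i$ has at most $\Delta/2^i$ updates for each sum, so its density is at most $2^{-i}$. The half-tick therefore has weight $O(1)$ and length $O(\log(2BN^*))$. The first half-tick is the transpose of a map of the same form, so the same bounds hold for it.

\emph{What the ticks compute.} Expand a product of $\nu$ ticks. Every term that leads from $x_0$ to $x_{2B}$ uses $M_1,\dots,M_{2B}$ once each, in this order, in distinct half-ticks. So $x_0$ contributes $\gamma_\nu Vx_0$ to $x_{2B}$, where $\gamma_\nu$ is the number of such terms. In particular, $\gamma_\nu=0$ for $\nu<B$ and $\gamma_B=1$.

Now perform the following steps for $\tau=1,\dots,T+B-1$:
\begin{enumerate}[label=(\Roman*)]
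\item if $\tau\le T$, add $u_\tau$ to $x_0$;\label{step:in}
\item perform a tick;\label{step:tick}
\item if $\tau\ge B$, add $x_{2B}$ to $v_{\tau-B+1}$.\label{step:out}
\end{enumerate}
This adds to $v_\sigma$ the vector
\[
\sum_{\tau\le\sigma}\gamma_{B+\sigma-\tau}Vu_\tau+\psi_\sigma,
\]
where $\psi_\sigma$ depends only on the initial borrowed values. Undo all steps \ref{step:in} and \ref{step:tick} in reverse order, which restores those values. Repeat the whole run with \ref{step:in} omitted and with a subtraction in \ref{step:out}, and undo its ticks as well. This cancels $\psi_\sigma$. The net effect is
\[
v\gets v+(G\otimes V)u,
\]
where $G=(\gamma_{B+\sigma-\tau})$ is a lower triangular $T\times T$ matrix with ones on the diagonal. We have used $O(B)$ ticks and $O(B)$ further rounds.

\emph{Removing $G$.} Apply $G^{-1}\otimes I_N$ to $u$ beforehand and $G\otimes I_N$ afterwards. The first map is forward substitution, with updates $u_\sigma\gets u_\sigma-G_{\sigma\tau}u_\tau$ for $\tau<\sigma$. Perform this update in round $\sigma+\tau$. The updates in one round are disjoint, and $u_\tau$ is final after round $2\tau-1$, before it is first used. Hence $2T$ rounds suffice, and their inverses in reverse order give the second map.

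All the density bounds used depend only on $B$ and $N^*$, so we obtain a common schedule.
\end{proof}

\section{Fourier transforms with few irrational multiplications}\label{sec:dft}

Throughout this section, $r\ge2$ is a fixed even integer and $n$ is sufficiently large in terms of $r$.

\begin{prop}\label{prop:dft}
There are a number field $K$ of degree $n^{o(1)}$ and an integer $q$ with
\begin{equation}\label{eq:q}
n^{1/(r+2)}(\log n)^{-4}\le q\le n^{1/(r+2)}
\end{equation}
such that the following holds. For every number field $L\supseteq K(\zeta_q)$, of degree $\delta$ say, the matrix $\Fo_q^{\otimes r}$ can be applied to a vector over $L$ by a rational linear circuit of cost
\[
O\bigl(q^r\delta\,(\sqrt{\log n}+\mu(8\delta))\bigr).
\]
The same bound holds for its inverse.
\end{prop}

It is essential that the implied constant does not depend on $r$.

\subsection{Choice of parameters}

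Put $y=3\ln\ln n$, and let $Q$ be the product of the primes $\ell\in(y,2y]$, which we call \emph{small}. By the prime number theorem, $Q=(\ln n)^{3+o(1)}$, and there are more than $\log n$ primes $p_1<p_2<\cdots$ in $(Q/4,Q/2]$. We call these \emph{large}. Let $q=p_1\cdots p_d$, with $d$ maximal subject to $q\le n^{1/(r+2)}$. Then \eqref{eq:q} holds. Finally, put $B=\lceil c_0\sqrt{\log(2y)}\rceil$, where we may assume $c_0\ge1$.

\begin{lemma}\label{lem:K}
There is a number field $K\ni\zeta_Q$ of degree $\kappa\le2^{y^3}$ over which $\Fo_\ell$ has a layered circuit with at most $B$ layers and $B\ell$ wires, for every small prime $\ell$.
\end{lemma}

\begin{proof}
Fix $\ell$ and take the complex circuit from Theorem~\ref{thm:ye}(b). Regard its $S\le B\ell$ wire coefficients as unknowns. The condition that the circuit computes $\Fo_\ell$ defines a non-empty algebraic set in $\C^S$, by equations of degree at most $B$ over $\Q(\zeta_\ell)$.

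If a coordinate takes infinitely many values on this set, it takes all but finitely many, so we can fix it at a rational value and keep the set non-empty. Repeating this, we reach a non-empty finite set. By B\'ezout's inequality \cite{Hei83}, it has at most $B^S$ points. It is stable under conjugation over $\Q(\zeta_\ell)$, so each of its points is defined over an extension of $\Q(\zeta_\ell)$ of degree at most $B^S$.

Let $K$ be the compositum of one such extension for each $\ell$. Then
\[
\log\kappa\le2y\,(\log(2y)+2By\log B)\le y^3.\qedhere
\]
\end{proof}

\subsection{Small primes}

\begin{lemma}\label{lem:small}
For $k\ge1$ and any number field $L\supseteq K$, the matrix $\Fo_Q^{\otimes k}$ can be applied to a vector over $L$ at a cost of $O(\sqrt{k\log Q}+y^7)$ per rational coordinate.
\end{lemma}

\begin{proof}
Up to permutations, $\Fo_Q^{\otimes k}$ is a Kronecker product of $m$ matrices $\Fo_\ell$ with $\ell$ small, where $2\le m\le k\log Q/\log y$. By Lemma~\ref{lem:K} and Theorem~\ref{thm:pipeline}, the matrices $I_{12B}\otimes\Fo_\ell$ have programmes over $K$ with a common schedule of weight $O(B)$ and length $O(y)$.

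Split the $m$ factors into groups of $\lceil m/2\rceil$ and $\lfloor m/2\rfloor$. Lemma~\ref{lem:kronecker} computes the product of either group on a batch of at most $(12B)^{\lceil m/2\rceil}$ vectors. Since $12B\le\sqrt y$, this number is at most $y^{\lfloor m/2\rfloor}$, so the other group supplies the batch, see \S\ref{sec:batch}.

The rational matrices cost $O(B\sqrt m)=O(\sqrt{k\log Q})$ per rational coordinate. There are $O(y)$ monomial matrices over $K$. By Lemma~\ref{lem:fields}, each costs $O(\log^2(2\kappa))=O(y^6)$ per rational coordinate.
\end{proof}

\subsection{Large primes}

\begin{proof}[Proof of Proposition~\ref{prop:dft}]
We take $K$ from Lemma~\ref{lem:K}. Its degree is $n^{o(1)}$ because $y=O(\log\log n)$.

Let $p$ be a prime factor of $q$. By \eqref{eq:chirp}, we have $\Fo_p=\mathsf O\,W\,\mathsf I$, where
\begin{itemize}
\item $\mathsf I$ places $\zeta_p^{-\binom b2}u_b$ in position $-b\bmod Q$, for $0\le b<p$, and zeros elsewhere;
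\item $W=(w_{a-a'})$ is a circulant matrix of order $Q$ with $w_j=\zeta_p^{\binom j2}$ for $0\le j\le2p-2$; and
\item $\mathsf O$ reads $\zeta_p^{-\binom a2}x_a$, for $0\le a<p$.
\end{itemize}
Set the remaining $w_j$ to zero, except for $w_{Q-1}$, which is free because $2p\le Q$. The determinant of $W$ is a polynomial of degree $Q$ in $w_{Q-1}$, so we can choose $w_{Q-1}\in L$ to make $W$ invertible. Since $\Fo_Q$ diagonalises circulant matrices, both $W$ and $W^{-1}$ are products of two copies of $\Fo_Q$ and monomial matrices over $L$.

Consider six blocks of $p$ coordinates. Let $u$ and $v$ be the first two, and let $x$ consist of $Q$ of the remaining $4p>Q$ coordinates. The sequence
\begin{align*}
x&\gets x+\mathsf Iu,& x&\gets Wx,& v&\gets v+\mathsf Ox,& x&\gets W^{-1}x,\\
x&\gets x-\mathsf Iu,& x&\gets Wx,& v&\gets v-\mathsf Ox,& x&\gets W^{-1}x
\end{align*}
computes $\mathsf S(\Fo_p)$. By Lemma~\ref{lem:shears}, $I_6\otimes\Fo_p$ is therefore a product of $O(1)$ matrices of three types: monomial matrices over $L$, rounds over $L$, and $\Fo_Q\oplus I_{6p-Q}$. The sequence of types does not depend on $p$.

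Up to permutations, $\Fo_q^{\otimes r/2}$ is a Kronecker product of $k=rd/2$ matrices $\Fo_p$. Take the Kronecker product of their factorisations, factor by factor. As $p>\sqrt Q$, we have $k\log Q\le r\log q\le\log n$. The costs per rational coordinate are as follows.
\begin{itemize}
\item A product of monomial matrices costs $O(\mu(8\delta))$, by Lemma~\ref{lem:fields}.
\item A product of rounds costs $O(\sqrt k+\mu(8\delta))$, by Lemma~\ref{lem:kronecker} with $h=1$.
\item A product of matrices $\Fo_Q\oplus I$ is, up to permutations, a direct sum of matrices $\Fo_Q^{\otimes k'}$ with $0\le k'\le k$. By Lemma~\ref{lem:small}, it costs $O(\sqrt{k\log Q}+y^7)=O(\sqrt{\log n})$.
\end{itemize}
This applies $\Fo_q^{\otimes r/2}$ to a batch of $6^k\le q^{r/2}$ vectors. Each half of $\Fo_q^{\otimes r}$ supplies such a batch for the other, which proves the bound. The inverse of $\Fo_q^{\otimes r}$ differs from it by a rational monomial matrix.
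\end{proof}

\section{From one variable to many}\label{sec:reduction}

Let $q,r\ge2$, and write $G_1=\langle X\rangle\cong\Z/q^r\Z$ and $G_0=(\Z/q\Z)^r$, both multiplicatively.

\begin{prop}\label{prop:reduction}
Let $L$ be a field of characteristic zero. A product in $L[G_1][s]/(s^r)$ can be computed from one product in $L[G_0][t]/(t^{3r})$, with $O_r(q^r)$ linear gates before and after it. These gates have rational coefficients.
\end{prop}

The second algebra is only three times as large as the first.

\subsection{A family of algebras}

Put $x_{r+1}=1$ and
\[
\mathcal A=L[t][x_1,\dots,x_r]\big/\bigl(x_i^q-(1-t+t\,x_{i+1}):1\le i\le r\bigr).
\]
The relations are monic and triangular, so $\mathcal A$ is a free $L[t]$-module with basis $x^e=x_1^{e_1}\cdots x_r^{e_r}$, where $0\le e_i<q$. At $t=0$ it becomes $L[G_0]$. At $t=1$ it becomes $L[G_1]$, with $x_i=X^{q^{i-1}}$.

\begin{lemma}\label{lem:degree}
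The coordinates of a product of two basis elements have degree at most $r$ in $t$.
\end{lemma}

\begin{proof}
The exponents in the product are at most $2q-2$. Reduce $x_1,\dots,x_r$ in this order. Each reduction raises the next exponent by at most one, so that exponent is at most $2q-1$ when its turn comes. Hence each relation is applied at most once to any term.
\end{proof}

\begin{lemma}\label{lem:hensel}
Let $a\in\{0,1\}$, $s=t-a$, and $J\ge1$. There is an isomorphism of $L[s]$-algebras
\[
\phi_a\colon\mathcal A/(s^J)\longrightarrow L[G_a][s]/(s^J)
\]
such that $\phi_a$ and $\phi_a^{-1}$ have linear circuits with rational coefficients and $O_{r,J}(q^r)$ gates.
\end{lemma}

\begin{proof}
Let $g_i\in G_a$ be the value of $x_i$ at $t=a$, with $g_{r+1}=1$. Let $\mathcal B\subseteq\Q[G_a][[s]]$ consist of the series whose coefficient of $s^j$ is supported on products of at most $j$ elements $g_i^{\pm1}$, for every $j$. This is a subring, and it is closed under the binomial series $\beta\mapsto\beta^{1/q}$ for $\beta\equiv1\bmod s$.

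Put $u_{r+1}=1$. For $i=r,\dots,1$, define $u_i=\beta_i^{1/q}$, where
\[
\beta_i=g_i^{-q}\,(1-t+t\,g_{i+1}u_{i+1})=
\begin{cases}
1-s+s\,g_{i+1}u_{i+1},&a=0,\\
(1+s)\,u_{i+1}-s\,g_{i+1}^{-1},&a=1.
\end{cases}
\]
By induction, $\beta_i$ and $u_i$ lie in $\mathcal B$ and are congruent to $1$ modulo $s$. The elements $g_iu_i$ satisfy the relations of $\mathcal A$, so $x_i\mapsto g_iu_i$ defines a homomorphism $\phi_a$. It is given by
\[
s^jx^e\longmapsto s^jg^e\,u_1^{e_1}\cdots u_r^{e_r}.
\]

The map $e\mapsto g^e$ is a bijection onto $G_a$. So, if the bases are ordered by $j$, the matrix of $\phi_a$ is triangular with ones on the diagonal. Since $u_1^{e_1}\cdots u_r^{e_r}\in\mathcal B$, each column has at most $J(2r+1)^J$ non-zero entries. We apply $\phi_a$ directly and $\phi_a^{-1}$ by forward substitution.
\end{proof}

\subsection{Reduction scheme}

\begin{proof}[Proof of Proposition~\ref{prop:reduction}]
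Take $\phi_1$ with $J=r$ and $\phi_0$ with $J=3r$. Given two elements of $L[G_1][s]/(s^r)$, proceed as follows.
\begin{enumerate}[label=(\Roman*)]
\item Apply $\phi_1^{-1}$ to both, and lift the results to elements of $\mathcal A$ whose coordinates have degree less than $r$ in $t$.
\item Apply $\phi_0$ to both lifts, multiply in $L[G_0][t]/(t^{3r})$, and apply $\phi_0^{-1}$.\label{step:mult}
\item Reduce the result modulo $(t-1)^r$ and apply $\phi_1$.\label{step:back}
\end{enumerate}
Step~\ref{step:mult} gives the product of the lifts modulo $t^{3r}$. By Lemma~\ref{lem:degree}, that product has degree at most $3r-2$ in $t$, so we know it exactly. Step~\ref{step:back} therefore returns the required product. Converting between powers of $t$ and powers of $t-1$ costs $O_r(1)$ for each basis element $x^e$, and the other linear steps are covered by Lemma~\ref{lem:hensel}.
\end{proof}

\section{The multiplication algorithm}\label{sec:algorithm}

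\subsection{Algorithm scheme}

Fix an even $r\ge2$, let $n$ be large, and take $q$ and $K$ from Proposition~\ref{prop:dft}. The field $K(\zeta_q)$ has degree at most $\kappa q\le q^2/r\le n/(rq^r)$. A number field has extensions of every degree, so there is a field $L\supseteq K(\zeta_q)$ whose degree $\delta=\kappa\lambda$ satisfies
\begin{equation}\label{eq:volume}
16n\le rq^r\delta\le17n.
\end{equation}
Put $n_1=\lceil\kappa/2\rceil$, $n_2=\lceil\lambda/2\rceil$, $n_3=\lceil q^r/2\rceil$, and $n_4=\lceil r/2\rceil$. Then $n_1n_2n_3n_4\ge n$. We multiply two rational polynomials in $z$ with $n$ coefficients as follows.
\begin{enumerate}[label=(\Roman*)]
\item Map both to $L[G_1][s]/(s^r)$ by the linear map
\[
z^{\,i_1+n_1i_2+n_1n_2i_3+n_1n_2n_3i_4}\longmapsto\theta^{i_1}\eta^{i_2}X^{i_3}s^{i_4},\qquad 0\le i_j<n_j.
\]\label{alg:pack}
\item Reduce their product to a product in $L[G_0][t]/(t^{3r})$, by Proposition~\ref{prop:reduction}.\label{alg:reduce}
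\item Apply $\Fo_q^{\otimes r}$ to each of the $3r$ coefficients, in $L[G_0]$, of both factors.\label{alg:dft}
\item Compute the resulting $q^r$ products in $L[t]/(t^{3r})$.\label{alg:point}
\item Apply the inverse transforms and complete the reduction of step~\ref{alg:reduce}.\label{alg:inverse}
\item Substitute $z$, $z^{n_1}$, $z^{n_1n_2}$, $z^{n_1n_2n_3}$ for $\theta$, $\eta$, $X$, $s$, and collect terms.\label{alg:unpack}
\end{enumerate}

\subsection{Correctness}

By Proposition~\ref{prop:reduction} and the convolution theorem, steps \ref{alg:reduce}--\ref{alg:inverse} compute the product in $L[G_1][s]/(s^r)$. The degrees of this product in $\theta,\eta,X,s$ are less than $\kappa,\lambda,q^r,r$, respectively. No reduction therefore takes place in any of the four variables, and step~\ref{alg:unpack} returns the product of the inputs. All steps other than \ref{alg:point} are linear, so the circuit is bilinear.

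\subsection{Complexity}\label{sec:complexity}

\begin{theorem}\label{thm:upper}
We have $\M(n)=O(n\sqrt{\log n})$ for $n\ge2$.
\end{theorem}

\begin{proof}
Steps \ref{alg:pack} and \ref{alg:unpack} and the reduction cost $O_r(n)$, by \eqref{eq:volume}. The $9r$ transforms cost $O(n\sqrt{\log n}+n\,\mu(8\delta))$, by Proposition~\ref{prop:dft}. Step~\ref{alg:point} costs $O(n\,\mu(24r\delta))$, by Lemma~\ref{lem:fields}. From \eqref{eq:q} and \eqref{eq:volume}, we get
\[
24r\delta\le408\,n^{2/(r+2)}(\log n)^{4r}\le n^{3/r}
\]
for large $n$. Hence there is an absolute constant $C_1$ such that, for every even $r$ and all $n\ge n_0(r)$,
\begin{equation}\label{eq:recurrence}
\M(n)/n\le C_1\,\mu(n^{3/r})+C_1\sqrt{\log n}.
\end{equation}

Fix an even $r\ge4$ with $C_1\sqrt{3/r}\le1/2$, and enlarge $n_0$ so that $n_0^{3/r}\ge2$. Choose $A\ge\max(1,2C_1)$ such that $\M(n)\le An\sqrt{\log n}$ for $2\le n<n_0$. For $n\ge n_0$, induction and \eqref{eq:recurrence} give
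\[
\M(n)/n\le\bigl(C_1A\sqrt{3/r}+C_1\bigr)\sqrt{\log n}\le A\sqrt{\log n}.\qedhere
\]
\end{proof}

\subsection{Positive characteristic}\label{sec:charp}

We now prove the upper bound in Theorem~\ref{thm:charp}. Replace $\Q$ by the prime field throughout, and take $n$ so large that $y$ exceeds the characteristic. Then $q$ and $Q$ are invertible. Let $0<\epsilon<1/4$. The argument needs three changes.
\begin{enumerate}[label=(\roman*)]
\item In Lemma~\ref{lem:kronecker}, we use Theorem~\ref{thm:openai}(a). The bound becomes $O_\epsilon(hNm^{1/2+\epsilon})$.
\item We let $K$ be generated by $\zeta_Q$, so that $\kappa\le Q$. By Gaussian elimination, each $\Fo_\ell$ has a programme over $K$ with at most $4y^2$ rounds, each containing one update. These programmes replace those of Theorem~\ref{thm:pipeline}. The bound in Lemma~\ref{lem:small} becomes $O_\epsilon(y^2(k\log Q)^{1/2+\epsilon}+y^7)$.
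\item The remaining uses of characteristic zero are inessential. The field $L$ contains $\zeta_q$, so it has more than $Q$ elements and $w_{Q-1}$ can be chosen. The binomial coefficients in Lemma~\ref{lem:hensel} lie in $\Z[1/q]$. Finite fields have extensions of every degree.
\end{enumerate}
The number of multiplications by constants of $L$ is unchanged. So \eqref{eq:recurrence} holds with its last term replaced by $O_\epsilon((\log n)^{1/2+2\epsilon})$. The same induction gives a cost of $O(n(\log n)^{1/2+2\epsilon})$, and $\epsilon$ is arbitrary.

\section{Optimal Toom--Cook algorithms}\label{sec:toom}

\subsection{A lower bound}

The following deduction from Theorem~\ref{thm:openai}(b) is standard, and we include it for completeness.

\begin{prop}\label{prop:lower}
Over any fixed field, every arithmetic circuit for the product of two polynomials with $n$ coefficients has $\Omega(n\sqrt{\log n})$ gates.
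\end{prop}

\begin{proof}
Pass to the algebraic closure, and let the circuit have $S$ gates. The input pairs $(a,b)$ at which no division by zero occurs form a non-empty Zariski open set. Let $\Omega$ be its projection to the $b$-coordinates, which is again open and non-empty.

Differentiate the circuit with respect to $a$ at such a pair. Each gate becomes a linear gate, so multiplication by a fixed $b\in\Omega$ has a linear circuit of cost at most $S$. Any polynomial $b$ is a sum of two elements of $\Omega$, since $\Omega$ meets $b-\Omega$. Hence multiplication by any fixed $b$ costs at most $2S+2n$.

Choose $N\in(n/6,n/2]$ to be a power of $2$, or a power of $3$ in characteristic two. By \eqref{eq:chirp}, $\Fo_N$ is computed by two diagonal matrices and one multiplication by the fixed polynomial $\sum_{j\le2N-2}\zeta_N^{\binom j2}z^j$. So $\Fo_N$ costs at most $2S+3n$, and Theorem~\ref{thm:openai}(b) applies.
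\end{proof}

Together with \S\ref{sec:charp} and Theorem~\ref{thm:upper}, this proves Theorem~\ref{thm:charp}.

\subsection{Evaluation and interpolation sequences}

\begin{proof}[Proof of Theorems~\ref{thm:toom} and \ref{thm:main}]
A Toom--Cook-$k$ scheme over $\C$ is an arithmetic circuit with at most $q_U+q_V+q_{W^T}+2k-1$ gates. Proposition~\ref{prop:lower} therefore gives the lower bound in Theorem~\ref{thm:toom} for large $k$. We decrease $c$ to cover the remaining $k\ge2$. The two middle inequalities are immediate.

For the upper bound, we use the factorisation of Vandermonde matrices at a geometric progression, as in \cite{BS05}. Put $u_i=\prod_{h=1}^i(2^h-1)$. The Newton expansion of $z^j$ at the nodes $1,2,4,\dots$ is
\[
z^j=\sum_{l=0}^j\frac{u_j}{u_lu_{j-l}}\prod_{h=0}^{l-1}(z-2^h).
\]
Setting $z=2^i$ gives
\[
2^{ij}=\sum_{l=0}^{\min(i,j)}\frac{u_i}{u_{i-l}}\cdot\frac{2^{\binom l2}}{u_l}\cdot\frac{u_j}{u_{j-l}}.
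\]
Thus $(2^{ij})_{0\le i,j\le2k-2}=DRD'R^{T}D$, where $D$ and $D'$ are invertible diagonal matrices and $R$ is the lower triangular Toeplitz matrix with entries $1/u_{i-l}$. The inverse of $R$ is also triangular Toeplitz. Each of $R^{\pm1}$ and their transposes is applied by one multiplication with a fixed polynomial. By Theorem~\ref{thm:upper}, evaluation and interpolation have rational linear circuits of cost $O(k\sqrt{\log k})$.

To keep all values integral, scale each gate by a common denominator of the linear form it computes. A gate then consists of two multiplications by fixed integers and one addition. Each output of the evaluation or interpolation is an integer, and is recovered by one exact division at the end. This proves Theorem~\ref{thm:toom}.

Taking $k=n$ gives a circuit with rational constants, $O(n\sqrt{\log n})$ gates, and $2n-1$ non-scalar multiplications. It is valid over every field of characteristic zero. With Proposition~\ref{prop:lower}, this proves Theorem~\ref{thm:main}.
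\end{proof}

\section{Discussion}\label{sec:discussion}

In characteristic zero, roots of unity change the complexity of polynomial multiplication by at most a constant factor. The same holds for the gain from Gaussian, Eisenstein, or cyclotomic points in Toom--Cook. The constant factors that Spiizer and Steiner optimise are therefore all that a ring extension can save in these operation counts. Our own constants are far too large to compete with their schemes at practical sizes.

Our results concern arithmetic complexity. As in the cost model of \cite[\S2.2]{SS26}, a multiplication by a fixed constant is charged independently of the size of the constant. We do not bound the heights of our constants or the time needed to find them. In particular, we have not shown that $n$-bit integers can be multiplied by Boolean circuits of size $O(n\sqrt{\log n})$, and we prove no lower bound for Boolean circuits.

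In positive characteristic, a factor $(\log n)^{o(1)}$ separates the two bounds in Theorem~\ref{thm:charp}. Theorem~\ref{thm:pipeline} holds over every field, and \S\ref{sec:charp} shows that the other steps carry over. The gap would therefore close given analogues in that characteristic of Theorem~\ref{thm:ye}(b), over the algebraic closure, and of the bound $O(2^k\sqrt k)$ for $Z^{\otimes k}$.

\end{document}
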